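\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dist}{dist}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\CIc}{C^\infty_{\rm c}}
\newcommand{\Pg}{\mathcal P_\gamma}
\newcommand{\Oo}{\mathcal O}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}
\numberwithin{prop}{section}

\begin{document}
\title[Trace formulas for Anosov flows]{A sharp local trace formula for Anosov flows and a counterexample to the global one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the local trace formula for Anosov flows with a remainder whose order is given by the density of Pollicott--Ruelle resonances. We then show that the remainder cannot be removed: the global trace formula conjectured by Dyatlov and Zworski is false. It fails for a generic time change of any Anosov flow, and there are two Anosov flows with the same resonances and different traces. We also improve the lower bounds on the number of resonances in strips.
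\end{abstract}

\maketitle

\section{Introduction}

Let $\varphi_t=\exp tV$ be a $C^\infty$ Anosov flow on a compact manifold $X$ of dimension $n\geq3$, and put $P=\frac1iV$. By the work of Butterley--Liverani \cite{BL} and Faure--Sj\"ostrand \cite{FaSj}, the resolvent $(P-\lambda)^{-1}:C^\infty(X)\to\mathcal D'(X)$ extends meromorphically from the upper half plane to $\CC$. Its poles are the \emph{Pollicott--Ruelle resonances}. We write $\Res(P)$ for their set and always count them with multiplicity.

Trace formulas compare the resonances with the measure
\begin{equation}\label{nu}
\nu(t):=\sum_{\gamma}\frac{T_\gamma^\#\,\delta(t-T_\gamma)}{|\det(I-\Pg)|}.
\end{equation}
Here $\gamma$ runs over closed orbits, $T_\gamma$ is the period, $T_\gamma^\#$ is the primitive period, and $\Pg$ is the linearized Poincar\'e map. The \emph{local trace formula} of Jin--Zworski \cite{JZ}, with a correction by Jin--Tao \cite{JT1}, says that for every $A>0$
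\begin{equation}\label{local}
\sum_{\mu\in\Res(P),\ \Im\mu>-A}e^{-i\mu t}+F_A(t)=\nu(t),\qquad t>0,
\end{equation}
where $\widehat F_A$ is holomorphic in $\Im\lambda<A$ and is $\Oo(\langle\lambda\rangle^{2n+1+\epsilon})$ for $\Im\lambda<A-\epsilon$. In this paper we ask how small the remainder is, and whether it disappears as $A\to\infty$.

The first answer is in terms of the density of resonances. Let $\kappa\geq0$ be any number such that, for every $A>0$,
\begin{equation}\label{density}
\#\{\mu\in\Res(P):\ \Im\mu>-A,\ |\Re\mu-r|\leq1\}=\Oo_A(\langle r\rangle^\kappa),\qquad r\in\RR.
\end{equation}
By the fractal Weyl bound of Faure--Tsujii \cite{FaTs} one can always take $\kappa=(n-1)/(1+\beta)<n-1$, where $\beta$ is a H\"older exponent of $E_s\oplus E_u$. For contact flows this is the exponent $(n-1)/2$ of Datchev--Dyatlov--Zworski \cite{DDZ}.

\begin{thm}\label{thm1}
For every $A>0$, formula \eqref{local} holds with a distribution $F_A\in\mathcal S'(\RR)$ supported in $[0,\infty)$ whose Fourier transform is holomorphic in $\Im\lambda<A$ and satisfies
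\begin{equation}\label{error}
|\widehat F_A(\lambda)|=\Oo_{A,\epsilon}(\langle\lambda\rangle^{\kappa+\epsilon}),\qquad \Im\lambda<A-\epsilon,\quad\text{for every }\epsilon>0.
\end{equation}
\end{thm}

For a contact flow in dimension three the exponent thus drops from $7+\epsilon$ to $1+\epsilon$. This is best possible: for geodesic flows on hyperbolic surfaces, \eqref{error} with exponent $1$ is false for every choice of $F_1$ (see \S\ref{sharp}).

The second question is whether there is a \emph{global trace formula},
\begin{equation}\label{global}
\sum_{\mu\in\Res(P)}e^{-i\mu t}=\nu(t),\qquad t>0.
\end{equation}
Its validity for all $C^\infty$ Anosov flows was suggested in \cite{DZ} and \cite{JZ}, and is stated as the Dyatlov--Zworski conjecture in \cite{Je1}. It holds for analytic flows by the results of Rugh \cite{Ru} and Fried \cite{Fr}. J\'ez\'equel \cite{Je2} proved it in a class of regularity containing all Gevrey classes; see also \cite{BJ,Je3}. In the opposite direction, J\'ez\'equel \cite{Je1} showed that a discrete time analogue fails for horseshoes with suitably chosen smooth weights. That suggested that the conjecture might be false, but, as he points out, those examples are not Anosov and their weights are not the natural ones. We disprove the conjecture.

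\begin{thm}\label{thm2}
{\rm(a)} There is a $C^\infty$ volume preserving Anosov flow on a compact five dimensional manifold, and a constant $c>0$, such that
\[
\lim_{A\to\infty}\ \sum_{\mu\in\Res(P),\ \Im\mu>-A}e^{-i\mu t}=\nu(t)+c\,\delta(t-1)\quad\text{in }\mathcal D'((0,\infty)).
\]
The series converges absolutely on test functions supported in $(\frac12,\infty)$.

{\rm(b)} There are two $C^\infty$ volume preserving Anosov flows on compact five dimensional manifolds which have the same resonances, with multiplicities, and whose measures \eqref{nu} give different masses to every positive integer.
\end{thm}

By part (b), the resonances do not determine $\nu$, even for large times. Hence no method of summation can make \eqref{global} true in general.

These examples are suspensions, but failure is typical in every dimension. We say that \eqref{global} \emph{holds on} $(t_0,\infty)$ if, for every $\psi\in\CIc((t_0,\infty))$, the series $\sum_\mu\widehat\psi(\mu)$ converges absolutely and has sum $\langle\nu,\psi\rangle$. This is the sense in which the formula is proved in \cite{Je2}.

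\begin{thm}\label{thm3}
Let $V$ generate an arbitrary Anosov flow. For $f$ in a residual subset of $C^\infty(X;(0,\infty))$, there is no $t_0$ such that \eqref{global} holds on $(t_0,\infty)$ for the Anosov flow generated by $V/f$.
\end{thm}

The main application of \eqref{local} is to lower bounds for
\[
N_A(r):=\#\{\mu\in\Res(P):\ |\mu|\leq r,\ \Im\mu>-A\}.
\]
We write $N_A(r)=\Omega(r^\delta)$ if $N_A(r)$ is not $o(r^\delta)$. Put
\begin{equation}\label{theta}
\theta_\gamma:=\frac1{T_\gamma}\sum_{z\in{\rm Spec}(\Pg),\ |z|>1}\log|z|,\qquad\theta_0:=\inf_\gamma\theta_\gamma.
\end{equation}
It was shown in \cite{JZ} that $N_A(r)=\Omega(r^\delta)$ if $\delta<1$ and $A>\theta_0(1+\frac{2n+1}{1-\delta})$. Jin--Tao \cite{JT2} obtained $N_A(r)\geq r^\delta/C$ for all large $r$. In both results the strip depends on $\delta$. Let $\sigma\in[0,\kappa]$ be the least nonnegative number such that $N_A(r)=\Oo_{A,\epsilon}(r^{1+\sigma+\epsilon})$ for all $A,\epsilon>0$.

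\begin{thm}\label{thm4}
For every $A>\theta_0$,
\begin{equation}\label{lower}
\liminf_{r\to\infty}\frac{\log N_A(r)}{\log r}\geq1-\frac{\sigma\theta_0}{A-\theta_0}.
\end{equation}
Moreover, there is a single $A$ such that $N_A(r)=\Omega(r^\delta)$ for all $\delta<1$.
\end{thm}

The suspension of a linear Anosov map has $N_A(r)\sim r/\pi$ \cite[Appendix B]{JZ}, so no exponent above $\delta=1$ can hold for all flows. We reach $\delta=1$ for almost every flow in a family of time changes.

\begin{thm}\label{thm5}
Let $\gamma_0$ be a primitive closed orbit of an Anosov flow, and let $f\in C^\infty(X;[0,\infty))$ vanish exactly on $\gamma_0$. Then for almost every $s>0$ the flow generated by $V/(1+sf)$ satisfies $N_A(r)=\Omega(r)$ for all $A>\theta_{\gamma_0}$.
\end{thm}

\medskip
\noindent{\bf Remarks.} 1. By \eqref{lower}, the essential spectral gap is at most $(1+\sigma)\theta_0<n\theta_0$. The bound in \cite{JZ} is $(2n+2)\theta_0$.

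\noindent
2. The construction behind Theorem \ref{thm2} also shows that there is no general upper bound on the number of resonances of a $C^\infty$ Anosov flow in a disc; see the end of \S\ref{endproof}. Such bounds do hold for Gevrey flows \cite{BJ,Je3}.

\noindent
3. We do not prove that $N_A(r)=\Omega(r)$ for \emph{every} Anosov flow. That question remains open.

\medskip

Theorem \ref{thm1} is deduced from the formula of \cite{JZ,JT1} by the Phragm\'en--Lindel\"of principle, using that the exponent $2n+1+\epsilon$ does not depend on $A$. Convexity has been applied to dynamical zeta functions before, for instance by Jakobson--Naud \cite{JN}.

The proof of Theorem \ref{thm2} draws on two constructions. One is J\'ez\'equel's idea \cite{Je1} of prescribing a determinant by a smooth weight on a horseshoe. The other is the family of Anosov maps with explicit resonances found by Slipantschuk--Bandtlow--Just \cite{SBJ}; see also \cite{PS}. The new point is that a skew product turns the weight into part of an unweighted Anosov map.

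Theorem \ref{thm4} uses the test functions of \cite{GZ,JZ,JT2}. Theorem \ref{thm5} adapts Herman's subharmonicity method \cite{He}. Subharmonicity in a parameter was used to count resonances in other settings by Christiansen \cite{Ch} and Bandtlow--Naud \cite{BN}.

\smallskip\noindent\textbf{Notation.}
We write $\langle\lambda\rangle=(1+|\lambda|^2)^{1/2}$ and $\widehat\psi(\lambda)=\int e^{-i\lambda t}\psi(t)dt$. For a distribution $w$ supported in $[0,\infty)$ we put $\mathcal Lw(\lambda)=\langle w,e^{i\lambda t}\rangle=\widehat w(-\lambda)$. Sums over $\mu$ are sums over resonances. The positive constants $c$ and $C$ may change from line to line.

\section{Preliminaries}

\subsection{Anosov flows}\label{anosov}
The flow is Anosov if $V\neq0$ and there is a continuous invariant splitting $TX=\RR V\oplus E_s\oplus E_u$ such that $d\varphi_t|_{E_s}$ and $d\varphi_{-t}|_{E_u}$ decay exponentially as $t\to+\infty$. As in \cite{DZ}, $\Pg=d\varphi_{-T_\gamma}|_{E_s\oplus E_u}$. We need the following standard facts; see \cite{FH}.

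\begin{enumerate}
\item[(i)] There are infinitely many primitive closed orbits. We have $\inf T_\gamma>0$, the number of $\gamma$ with $T_\gamma\leq T$ is $\Oo(e^{CT})$, and $c\leq|\det(I-\Pg)|\leq Ce^{CT_\gamma}$.
\item[(ii)] The flow is expansive: for each $\epsilon>0$ there is $\epsilon_0>0$ with the following property. If $\alpha$ is an increasing homeomorphism of $\RR$ fixing $0$, and $d(\varphi_tx,\varphi_{\alpha(t)}y)\leq\epsilon_0$ for all $t$, then $y=\varphi_sx$ with $|s|\leq\epsilon$.
\item[(iii)] Each closed orbit has a neighbourhood containing no closed orbit with a different image.
\item[(iv)] If $f>0$ is smooth, then $V/f$ generates an Anosov flow with the same closed orbits and the same numbers $\det(I-\Pg)$. Its periods are $\int_\gamma f:=\int_0^{T_\gamma}f(\varphi_tx)dt$, $x\in\gamma$.
\end{enumerate}
It is immediate from \eqref{theta} that
\begin{equation}\label{iterate}
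|\det(I-\Pg^j)|\leq2^{n-1}e^{j\theta_\gamma T_\gamma},\qquad j\geq1.
\end{equation}

\subsection{Resonances}
All resonances lie in $\Im\mu\leq0$, because $e^{-itP}=\varphi_{-t}^*$ preserves the supremum norm. We quote two results. The first is \cite[Theorem 1]{JZ} in the form given in \cite[Theorem 1]{JT1}, and the second is the main theorem of \cite{FaTs}.

\begin{prop}\label{pJZ}
For every $A>0$ there is $F_A^0\in\mathcal S'(\RR)$, supported in $[0,\infty)$, for which \eqref{local} holds in $\mathcal D'((0,\infty))$. Its Fourier transform is holomorphic in $\Im\lambda<A$, and is $\Oo_{A,\epsilon}(\langle\lambda\rangle^{2n+1+\epsilon})$ in $\Im\lambda<A-\epsilon$ for every $\epsilon>0$.
\end{prop}

\begin{prop}
If $E_s\oplus E_u$ is H\"older continuous with exponent $\beta\in(0,1]$, then \eqref{density} holds with $\kappa=(n-1)/(1+\beta)$.
\end{prop}

\subsection{The dynamical zeta function}
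By (i) we can fix $B\geq1$ with $\int e^{-(B-1)t}d\nu(t)<\infty$. For $\Im\lambda\geq B$ put
\begin{equation}\label{zeta}
Z(\lambda):=\mathcal L\nu(\lambda),\qquad
\zeta(\lambda):=\exp\Big(-\sum_\gamma w_\gamma e^{i\lambda T_\gamma}\Big),\qquad
w_\gamma:=\frac{T_\gamma^\#}{T_\gamma|\det(I-\Pg)|}.
\end{equation}
Both $Z$ and $\log\zeta$ are bounded in that half plane, and $Z=i\zeta'/\zeta$. By \cite{GLP,DZ}, $\zeta$ extends to an entire function whose zeros, with multiplicities, are the resonances. The numbers $w_\gamma$ are invariant under time changes.

\section{Estimates on the remainder}

\subsection{Proof of Theorem \ref{thm1}}
Put $m=\lfloor\kappa\rfloor+1$. For $\mathcal R\subset\Res(P)\cap\{\Im\mu>-A\}$ define
\[
U_{\mathcal R}(\lambda):=\sum_{\mu\in\mathcal R}\frac{i}{\lambda-\mu}\Big(\frac{\lambda-i}{\mu-i}\Big)^m.
\]

\begin{lem}\label{lU}
The series converges locally uniformly outside $\mathcal R$, and
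\[
|U_{\mathcal R}(\lambda)|\leq C_{A,\epsilon}\langle\lambda\rangle^\kappa\log(2+|\lambda|)\quad\text{when }\dist(\lambda,\mathcal R)\geq\epsilon.
\]
\end{lem}

\begin{proof}
Suppose that $\mu\in\mathcal R$ and $\Re\mu\in[j,j+1)$, $j\in\ZZ$. Then $|\mu-i|\geq c\langle j\rangle$ and $|\lambda-\mu|\geq c\langle\lambda-j\rangle$. By \eqref{density}, the sum of the absolute values of the terms is at most
\[
C\langle\lambda\rangle^m\sum_{j\in\ZZ}\langle j\rangle^{\kappa-m}\langle\lambda-j\rangle^{-1}.
\]
Since $-1\leq\kappa-m<0$, each of the ranges $|j|\leq|\lambda|/2$, $|\lambda|/2<|j|<2|\lambda|$ and $|j|\geq2|\lambda|$ contributes $\Oo(\langle\lambda\rangle^{\kappa-m}\log(2+|\lambda|))$ to the last sum.
\end{proof}

Write $U_A$ for $U_{\mathcal R}$ when $\mathcal R$ consists of all resonances with $\Im\mu>-A$. Put
\[
u_A:=\sum_{\Im\mu>-A}(\mu-i)^{-m}(i\partial_t-i)^m\big(\mathbf 1_{t>0}\,e^{-i\mu t}\big),\qquad F_A:=\nu-u_A.
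\]
The series converges in $\mathcal S'(\RR)$. Indeed, one integration by parts shows that its terms are $\Oo(\langle\mu\rangle^{-m-1})$ on test functions, and $m>\kappa$. On $t>0$ the term indexed by $\mu$ equals $e^{-i\mu t}$, so $F_A$ satisfies \eqref{local}. Also $\mathcal Lu_A=U_A$ in the upper half plane. Thus $G_A:=\mathcal LF_A=Z-U_A$ satisfies
\begin{equation}\label{top}
|G_A(\lambda)|\leq C_A\langle\lambda\rangle^\kappa\log(2+|\lambda|),\qquad\Im\lambda\geq B.
\end{equation}

The distribution $F_A-F_A^0$ is supported at $0$. Hence $F_A$ is tempered and $G_A-\mathcal LF_A^0$ is a polynomial. By \eqref{top} and Proposition \ref{pJZ}, its degree is at most $N:=\max(2n+2,\kappa+1)$. Therefore $G_A$ is holomorphic in $\Im\lambda>-A$, and
\begin{equation}\label{bottom}
|G_A(\lambda)|\leq C_A\langle\lambda\rangle^N,\qquad\Im\lambda\geq1-A.
\end{equation}
Note that $N$ does not depend on $A$.

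Now fix $A$ and $\epsilon$, and take $A'>A+1$. We apply the Phragm\'en--Lindel\"of convexity theorem \cite[\S5.65]{Ti} to $G_{A'}$ in the strip $1-A'\leq\Im\lambda\leq B$. The exponent of growth is at most $\kappa+\epsilon/2$ on the upper side by \eqref{top}, and at most $N$ in the whole strip by \eqref{bottom}. We obtain
\[
|G_{A'}(\lambda)|\leq C\langle\lambda\rangle^{\kappa+\frac\epsilon2+N\frac{A+B}{A'+B-1}},\qquad-A\leq\Im\lambda\leq B.
\]
If $A'$ is large, the exponent is less than $\kappa+\epsilon$. Finally,
\[
G_A=G_{A'}+U_{\mathcal R},\qquad\mathcal R=\Res(P)\cap\{-A'<\Im\mu\leq-A\},
\]
and Lemma \ref{lU} bounds the second term when $\Im\lambda>\epsilon-A$. Together with \eqref{top} this proves \eqref{error}.\qed

\medskip
Since $Z=G_{A+2}+U_{A+2}$, we also have
\begin{equation}\label{Zbound}
|Z(\lambda)|\leq C_{A,\epsilon}\langle\lambda\rangle^{\kappa+\epsilon}\quad\text{if }\Im\lambda\geq-A\text{ and }\dist(\lambda,\Res(P))\geq\epsilon.
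\end{equation}

\subsection{Optimality}\label{sharp}
Consider the geodesic flow of a compact oriented hyperbolic surface $\Sigma$. Here $\kappa=1$ and $\zeta(\lambda)=\prod_{k\geq1}Z_{\rm Sel}(k-i\lambda)$, where $Z_{\rm Sel}$ is the Selberg zeta function. Up to finitely many exceptions, the resonances with $\Im\mu>-1$ are therefore $-\frac i2\pm r_j$, where $\frac14+r_j^2$ are the eigenvalues of the Laplacian. For $0<t<\inf T_\gamma$, the Selberg trace formula gives
\[
\sum_j\cos(r_jt)=-\frac{{\rm vol}(\Sigma)}{8\pi}\,\frac{\cosh(t/2)}{\sinh^2(t/2)}.
\]
Let $F_1$ be any tempered distribution supported in $[0,\infty)$ which satisfies \eqref{local} with $A=1$. Then $t^2F_1(t)=c_0+\Oo(t)$ as $t\to0+$, where $c_0={\rm vol}(\Sigma)/\pi$. As $y\to+\infty$,
\[
\partial_y^2\,\widehat F_1(-iy)=\langle t^2F_1,e^{-yt}\rangle=q(y)+c_0y^{-1}+\Oo(y^{-2}),
\]
where the polynomial $q$ accounts for terms supported at $t=0$. Integrating twice, we find that $\widehat F_1(-iy)$ is the sum of a polynomial and $c_0y\log y+\Oo(y)$. In particular it is not $\Oo(y)$.

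\section{Proof of the failure of the global formula}

\subsection{Sketch of the proof}
The flows in Theorem \ref{thm2} are suspensions, with return time $1$, of volume preserving Anosov diffeomorphisms $\Psi$ of $\TT^4$. For such a flow,
\begin{equation}\label{susp}
\nu=\sum_{p\geq1}\tau_p\,\delta(t-p),\qquad\tau_p=\sum_{\Psi^p(x)=x}\frac1{|\det(I-d\Psi^p(x))|},
\end{equation}
and $\zeta(\lambda)=D(e^{i\lambda})$, where $D(z)=\exp(-\sum_p\tau_pz^p/p)$.

We take for $\Psi$ a skew product over a linear map of $\TT^2$. The fibre maps depend on a real parameter, and the trace of a composition depends only on the product of the parameters (\S\ref{fibres}). We let the parameter vanish outside a neighbourhood of a horseshoe, and on the horseshoe we let it record return times (\S\ref{base}). As a result, any real entire function equal to $1$ at the origin occurs, after rescaling, as a factor of $D$. The remaining factors are explicit (\S\ref{determinant}).

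\subsection{The fibre maps}\label{fibres}
We identify the fibre with $\{y\in\CC^2:|y_1|=|y_2|=1\}$. For $a\in(-1,1)$, following \cite{SBJ}, put
\[
\Phi_a(y_1,y_2):=\big(y_1y_2\,\beta_a(y_1),\ y_2\,\beta_a(y_1)\big),\qquad\beta_a(z):=\frac{z+a}{1+az}.
\]
This is the composition of the shears $(y_1,y_2)\mapsto(y_1,y_2\beta_a(y_1))$ and $(y_1,y_2)\mapsto(y_1y_2,y_2)$. Hence it is a diffeomorphism preserving the normalized Haar measure $dy$. The map $\Phi_0$ is the automorphism given by $L_0:=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$.

\begin{lem}\label{lfibre}
Let $\Phi=\Phi_{a_p}\circ\dots\circ\Phi_{a_1}$ and $a=a_1\cdots a_p$. Then
\[
\sum_{\Phi(y)=y}\frac1{|\det(I-d\Phi(y))|}=1+2\sum_{k\geq1}a^k.
\]
\end{lem}

\begin{proof}
In angular coordinates $d\Phi_{a_j}=\left(\begin{smallmatrix}1+\beta&1\\\beta&1\end{smallmatrix}\right)$, where $\beta=|\beta_{a_j}'(y_1)|>0$. Thus $d\Phi$ has positive entries and determinant $1$. Its trace then exceeds $2$, so the fixed points are nondegenerate.

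Put $e_{j,k}=y_1^jy_2^k$ and $c_{j,k}=\int(e_{j,k}\circ\Phi)\,\overline{e_{j,k}}\,dy$. Let $K_\epsilon=\sum e^{-\epsilon(j^2+k^2)}e_{j,k}$ be the heat kernel. By nondegeneracy, the sum over the fixed points is the limit, as $\epsilon\to0+$, of
\[
\int K_\epsilon(\Phi(y)y^{-1})\,dy=\sum_{j,k\in\ZZ}e^{-\epsilon(j^2+k^2)}c_{j,k}.
\]
We now compute $c_{j,k}$.

Each $\Phi_{a_l}$ is holomorphic near the closed unit bidisc and maps it into itself. Near the origin,
\[
\Phi(y)=\big(\Oo(|y|^2),\ ay_2+\Oo(|y|^2)\big).
\]
If $j,k\geq0$, then $c_{j,k}$ is the Taylor coefficient of $y_1^jy_2^k$ in $e_{j,k}\circ\Phi$. That function vanishes to order at least $2j+k$. Hence $c_{j,k}=0$ for $j\geq1$, while $c_{0,k}=a^k$.

If $j\geq1$ and $k\leq-1$, we use $\overline{c_{j,k}}=\int(e_{j,k}\circ\Phi^{-1})\,\overline{e_{j,k}}\,dy$. In the coordinates $(y_1,v)=(y_1,1/y_2)$ we have $e_{j,k}=y_1^jv^{|k|}$ and
\[
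\Phi_{a_l}^{-1}(y_1,v)=\big(y_1v,\ v\,\beta_{a_l}(y_1v)\big).
\]
These are again holomorphic self-maps of the bidisc which fix $0$ and whose first components vanish to second order. The same argument gives $c_{j,k}=0$.

The remaining coefficients are given by $c_{-j,-k}=\overline{c_{j,k}}$. So the only nonzero ones are $c_{0,k}=a^{|k|}$, $k\in\ZZ$.
\end{proof}

\subsection{The base map}\label{base}
Let $\lambda_0>1$ and $\lambda_0^{-1}$ be the eigenvalues of $L_0$, and write $(1,0)=e_++e_-$ with $L_0e_\pm=\lambda_0^{\pm1}e_\pm$. For an integer $q\geq 1$ put $L=L_0^{2q}$ and $\Lambda=\lambda_0^{2q}$. We use coordinates $(u,s)$ on $\RR^2$ defined by $x=\lambda_0^{-q}(ue_+-se_-)$. Then $L(u,s)=(\Lambda u,s/\Lambda)$, and the lattice point $L_0^q(1,0)$ has coordinates $(\Lambda,-1)$. Fix $q$ so large that $\Lambda\geq10$ and that the square $Q=\{|u|,|s|\leq2\}$ embeds in $\TT^2=\RR^2/\ZZ^2$.

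For $\omega\in\{0,1\}$ let $Q_\omega=\{|u-\omega|\leq2/\Lambda,\ |s|\leq2\}\subset Q$. On the torus, $L$ maps $Q_\omega$ into $Q$ by
\[
(u,s)\mapsto\big(\Lambda(u-\omega),\ s/\Lambda+\omega\big).
\]
This recursion has a unique bounded solution for each itinerary. Hence the orbits $(u_j,s_j)_{j\in\ZZ}$ contained in $Q_0\cup Q_1$ correspond bijectively to the sequences $\omega\in\{0,1\}^\ZZ$, through
\begin{equation}\label{coding}
u_j=\sum_{i\geq0}\omega_{j+i}\Lambda^{-i}\in[0,\tfrac{10}9],\qquad s_j=\sum_{i\geq0}\omega_{j-1-i}\Lambda^{-i}\in[0,\tfrac{10}9].
\end{equation}

Choose $\chi_0\in\CIc((-2,2);[0,1])$ equal to $1$ on $[0,\frac{10}9]$, and $\chi_1\in\CIc((\frac12,2);[0,1])$ equal to $1$ on $[1,\frac{10}9]$. For a power series $b(z)=\sum b_\ell z^\ell$ put $\|b\|_R=\sum|b_\ell|R^\ell$. Suppose that $b$ is entire, has real coefficients, and $b(0)=0$. We define $a_b:\TT^2\to\RR$ by
\[
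a_b:=\chi_0(s)\Big(\chi_0(\Lambda u)+\sum_{\ell\geq1}b_\ell\,\chi_1\big(\Lambda^\ell(u-1)\big)\Big)\ \text{ on }Q,\qquad a_b:=0\ \text{ elsewhere}.
\]
The summands have disjoint supports, contained in $Q_0\cup Q_1$. The series converges in every $C^k$, and $\|a_b\|_{C^k}\leq C_k(1+\|b\|_{\Lambda^k})$. Thus $a_b$ is smooth.

Consider a periodic orbit \eqref{coding}. If $\omega_j=0$, then $\Lambda u_j=u_{j+1}$, and so $a_b(u_j,s_j)=1$. If $\omega_j=1$ and the next $1$ is in position $j+\ell$, then $\Lambda^\ell(u_j-1)=u_{j+\ell}\in[1,\frac{10}9]$, and so $a_b(u_j,s_j)=b_\ell$. Every other periodic orbit contains a zero of $a_b$.

\begin{lem}\label{lbase}
Put $W_p(x)=\prod_{j=0}^{p-1}a_b(L^jx)$ and
\begin{equation}\label{hk}
h_k(z):=1-\sum_{\ell\geq1}b_\ell^kz^\ell,\qquad k\geq1.
\end{equation}
Then, as formal power series,
\[
\sum_{p\geq1}\frac{z^p}p\sum_{L^px=x}W_p(x)^k=-\log(1-z)-\log h_k(z).
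\]
\end{lem}

\begin{proof}
The inner sum is a sum over $\omega\in\{0,1\}^{\ZZ/p\ZZ}$. The zero sequence contributes $-\log(1-z)$. Consider the sequences with $r\geq1$ ones. To give such a sequence with one of its ones marked is to give a position in $\ZZ/p\ZZ$ and the successive gaps $\ell_1+\dots+\ell_r=p$. These sequences therefore contribute
\[
\frac pr\sum_{\ell_1+\dots+\ell_r=p}b_{\ell_1}^k\cdots b_{\ell_r}^k
\]
to the inner sum. Summing over $p$ and $r$ gives $\sum_r(1-h_k(z))^r/r=-\log h_k(z)$.
\end{proof}

\subsection{The determinant}\label{determinant}
For small $\rho>0$ define
\[
\Psi_b(x,y):=\big(Lx,\ \Phi_{\rho a_b(x)}(y)\big).
\]
This is a $C^\infty$ volume preserving diffeomorphism of $\TT^4$. The Anosov property is $C^1$ open and $L\times\Phi_0$ is Anosov. Hence there is $\rho_0\in(0,\frac12)$ such that $\Psi_b$ is Anosov whenever
\begin{equation}\label{small}
\rho(1+\|b\|_\Lambda)\leq\rho_0.
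\end{equation}

\begin{prop}\label{pdet}
Under the assumption \eqref{small}, the determinant of $\Psi_b$ is
\begin{equation}\label{Db}
D_b(z)=(1-z)\prod_{j\geq1}\prod_{k\geq1}\Big[(1-\rho^k\Lambda^{-j}z)\,h_k(\rho^k\Lambda^{-j}z)\Big]^{2j},\qquad z\in\CC.
\end{equation}
\end{prop}

\begin{proof}
The differential of $\Psi_b^p$ is block triangular. The map $L^p$ has exactly $|\det(I-L^p)|$ fixed points, and
\begin{equation}\label{detL}
\frac1{|\det(I-L^p)|}=\frac{\Lambda^p}{(\Lambda^p-1)^2}=\sum_{j\geq1}j\Lambda^{-jp}.
\end{equation}
Applying Lemma \ref{lfibre} over each fixed point of $L^p$, we get
\[
\tau_p=1+\sum_{j\geq1}2j\Lambda^{-jp}\sum_{k\geq1}\rho^{kp}\sum_{L^px=x}W_p(x)^k.
\]
Since $|\rho^pW_p|\leq2^{-p}$, the resulting series for $\sum\tau_pz^p/p$ converges absolutely for small $z$. Lemma \ref{lbase} then gives \eqref{Db} for small $z$.

By \eqref{small}, $|b_\ell^k\rho^{k\ell}|\leq2^{1-k}|b_\ell|$. So for $|z|\leq R$ the expression in square brackets is $1+\Oo_R(2^{-k}\Lambda^{-j})$, and the product converges to an entire function.
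\end{proof}

\subsection{End of the proof}\label{endproof}
\begin{proof}[Proof of Theorem \ref{thm2}(a)]
Take $b(z)=1-e^z$, so that $h_1(z)=e^z$, and choose $\rho$ satisfying \eqref{small}. Separating the factors $h_1$ in \eqref{Db}, we obtain
\[
D_b(z)=e^{cz}D_0(z),\qquad c=\frac{2\rho\Lambda}{(\Lambda-1)^2}.
\]
Apart from $1-z$, the factors of $D_0$ are $1-w$ and $h_k(w)$ with $k\geq2$, where $w=\rho^k\Lambda^{-j}z$. Each of these is bounded in modulus by $\sum_{\ell\geq0}|w|^\ell/(\ell!)^2\leq e^{2|w|^{1/2}}$. Since $\sum_{j,k}j\rho^{k/2}\Lambda^{-j/2}<\infty$, it follows that $\log|D_0(z)|\leq C|z|^{1/2}$.

By Hadamard's theorem, $D_0(z)=\prod_l(1-z/z_l)$, and $\sum_l|z_l|^{-t_1}<\infty$ for every $t_1>\frac12$. Comparing the Taylor coefficients of the logarithms, we find
\begin{equation}\label{defect}
\sum_lz_l^{-1}=\tau_1+c,\qquad\sum_lz_l^{-p}=\tau_p\quad\text{for }p\geq2.
\end{equation}
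The resonances of the suspension are the solutions of $e^{i\mu}=z_l$. By Poisson summation,
\[
\sum_{\Im\mu>-A}e^{-i\mu t}=\sum_{p\geq1}\Big(\sum_{|z_l|<e^A}z_l^{-p}\Big)\delta(t-p),\qquad t>0.
\]
By \eqref{defect} and \eqref{susp}, this tends to $\nu+c\,\delta(t-1)$ as $A\to\infty$.

Finally, let $\psi$ be a test function supported in $[t_1,\infty)$, with $t_1>\frac12$. Then $|\widehat\psi(\mu)|\leq C\langle\mu\rangle^{-2}e^{t_1\Im\mu}$ for $\Im\mu\leq0$. Hence $\sum_\mu|\widehat\psi(\mu)|\leq C\sum_l|z_l|^{-t_1}<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(b)]
Put $\Pi_b(z)=\prod_{k\geq2}h_k(\rho^{k-1}z)$. By \eqref{Db},
\begin{equation}\label{Db2}
D_b(z)=D_*(z)\prod_{j\geq1}\Big[\big((1-b)\Pi_b\big)(\rho\Lambda^{-j}z)\Big]^{2j},
\end{equation}
where $D_*$ does not depend on $b$. Let $g(z)=e^z-1$. We will find real entire functions $b,\tilde b$, vanishing at $0$, such that
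\begin{equation}\label{system}
1-b=\Pi_{\tilde b},\qquad1-\tilde b=e^g\,\Pi_b.
\end{equation}

The norms $\|\cdot\|_R$ are Banach algebra norms. Put $r_0=1+2\|e^g\|_\Lambda$, and let $\mathcal B$ be the set of real power series $b$ with $b(0)=0$ and $\|b\|_\Lambda\leq r_0$. Take $b,b^*\in\mathcal B$, and let $h_k,h_k^*$ be the corresponding series \eqref{hk}. The coefficients of $b$ and $b^*$ are bounded by $r_0$, so
\begin{gather*}
\|h_k(\rho^{k-1}\,\cdot)-1\|_\Lambda\leq r_0(\rho r_0)^{k-1},\\
\|(h_k-h_k^*)(\rho^{k-1}\,\cdot)\|_\Lambda\leq k(\rho r_0)^{k-1}\|b-b^*\|_\Lambda.
\end{gather*}
For small $\rho$ it follows that $\|\Pi_b-1\|_\Lambda\leq C\rho$ and $\|\Pi_b-\Pi_{b^*}\|_\Lambda\leq C\rho\|b-b^*\|_\Lambda$. Thus, if $\rho$ is small enough, the map
\[
(b,\tilde b)\mapsto(1-\Pi_{\tilde b},\ 1-e^g\Pi_b)
\]
is a contraction of $\mathcal B\times\mathcal B$. Its fixed point solves \eqref{system}. We may also assume that $\rho(1+r_0)\leq\rho_0$, so that $b$ and $\tilde b$ satisfy \eqref{small}.

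To see that $b$ and $\tilde b$ are entire, suppose that $\|b\|_R$ and $\|\tilde b\|_R$ are finite. For $k\geq2$,
\[
\|h_k(\rho^{k-1}\,\cdot)-1\|_{R/\rho}=\sum_{\ell\geq1}|b_\ell|^k\rho^{(k-2)\ell}R^\ell\leq r_0(\rho r_0)^{k-2}\|b\|_R.
\]
This is summable in $k$, so $\|\Pi_b\|_{R/\rho}<\infty$, and the same holds for $\Pi_{\tilde b}$. By \eqref{system}, $\|b\|_{R/\rho}$ and $\|\tilde b\|_{R/\rho}$ are finite. Starting from $R=\Lambda$ and iterating, we conclude that both series are entire.

It follows from \eqref{system} that $(1-\tilde b)\Pi_{\tilde b}=e^g(1-b)\Pi_b$. Then \eqref{Db2} gives
\[
D_{\tilde b}(z)=D_b(z)\exp\Big(\sum_{j\geq1}2j\,g(\rho\Lambda^{-j}z)\Big).
\]
The two determinants have the same zeros, so the suspensions of $\Psi_b$ and $\Psi_{\tilde b}$ have the same resonances. On the other hand, by \eqref{detL},
\[
\tau_p-\tilde\tau_p=\frac{\rho^p}{(p-1)!}\,\frac{2\Lambda^p}{(\Lambda^p-1)^2}\neq0\qquad\text{for all }p\geq1.\qedhere
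\]
\end{proof}

\noindent{\bf Remark.} In Proposition \ref{pdet}, $h_1=1-b$ may be any real entire function with $h_1(0)=1$, and each zero $z$ of $h_1$ produces resonances with $e^{i\mu}=\Lambda z/\rho$. The counting function of the zeros of such a function can grow arbitrarily fast. Hence so can $\#\{\mu\in\Res(P):|\mu|\leq r\}$.

\section{Proof of generic failure}

We show that the global formula restricts the growth of $\zeta$, and that a generic time change obeys no such restriction. The first step is a variant of the relation between trace formulas and growth of determinants studied in \cite{Je1,Je2}.

\begin{prop}\label{pgrowth}
If \eqref{global} holds on some half line $(t_0,\infty)$, then there is $C$ such that $\log|\zeta(\lambda)|\leq Ce^{C|\lambda|}$ for all $\lambda\in\CC$.
\end{prop}

\begin{proof}
Put $a=t_0+1$. By the uniform boundedness principle there is $k$ such that $\sum_\mu|\widehat\psi(\mu)|\leq C\|\psi\|_{C^k}$ for smooth $\psi$ supported in $[a,a+1]$. Take $\psi(t)=\psi_0(R(t-a))$, where $R\geq1$ and $\psi_0\in\CIc((0,1))$ is nonnegative and nonzero. Since $|\widehat\psi_0|\geq c$ on the unit disc, we get $\sum_{|\mu|\leq R}e^{a\Im\mu}\leq CR^{k+1}$. Consequently,
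\begin{equation}\label{summable}
\sum_\mu e^{a\Im\mu}\langle\mu\rangle^{-k-2}<\infty,\qquad\#\{\mu:|\mu|\leq R\}\leq Ce^{CR}.
\end{equation}
If $\psi$ is supported in a subinterval of $[a,\infty)$ of length $2$, integration by parts gives
\begin{equation}\label{ibp}
|\widehat\psi(\mu)|\leq Ce^{a\Im\mu}\langle\mu\rangle^{-k-2}\|\psi\|_{C^{k+2}},\qquad\Im\mu\leq0.
\end{equation}

Let $\chi\in C^\infty(\RR)$ vanish for $t\leq a$ and equal $1$ for $t\geq a+1$. For $\Im\lambda>B$, apply \eqref{global} to $(\chi(t-j)-\chi(t-j-1))e^{i\lambda t}$ and sum over $j\geq0$. The double series converges absolutely by \eqref{summable} and \eqref{ibp}. After one integration by parts we obtain
\[
Z(\lambda)=\langle\nu,(1-\chi)e^{i\lambda t}\rangle+\sum_\mu\frac i{\lambda-\mu}\int\chi'(t)e^{i\lambda t}e^{-i\mu t}dt.
\]
By \eqref{summable} and \eqref{ibp} again, this identity continues to $\CC\setminus\Res(P)$, and
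\[
|Z(\lambda)|\leq Ce^{C|\lambda|}\big(1+\dist(\lambda,\Res(P))^{-1}\big).
\]

Let $R\geq B$. By the counting bound in \eqref{summable}, there is $R'\in[R,R+1]$ such that the circle $|\lambda|=R'$ is at distance at least $ce^{-CR}$ from $\Res(P)$. Integrate $\zeta'/\zeta=-iZ$ along this circle, starting from $iR'$, where $\log\zeta$ is bounded. This gives $\log|\zeta|\leq Ce^{CR}$ on the circle, and the maximum principle gives the same bound inside.
\end{proof}

The perturbation argument needs a standard separation property, whose proof we include.

\begin{lem}\label{lsep}
There is $K_0$ such that, for $T\geq1$, two closed orbits with different images and periods at most $T$ are at distance at least $e^{-K_0T}$ from each other.
\end{lem}

\begin{proof}
Let $x,y$ have periods $T_1,T_2\leq T$, and suppose that $d(x,y)<e^{-K_0T}$. We call a quantity small if it is at most $e^{(C-K_0)T}$, with $C$ independent of $K_0$ and $T$, and we take $K_0$ large.

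The map $\varphi_t$ is $e^{C|t|}$-Lipschitz and $\varphi_{T_2}y=y$, so the distance from $x':=\varphi_{T_2}x$ to $x$ is small. Both points have period $T_1$, so $\sup_td(\varphi_tx,\varphi_tx')$ is small. Expansivity gives $x'=\varphi_sx$ with $s$ close to $0$, and then $|s|$ is small because $V\neq0$. Thus $T_2-s$ is a period of $x$.

Put $\alpha(t)=tT_2/(T_2-s)$. The function $t\mapsto d(\varphi_tx,\varphi_{\alpha(t)}y)$ has period $T_2-s$. It is small on $[0,T_2-s]$, since $|\alpha(t)-t|\leq|s|$ there. By expansivity, $y$ lies on the orbit of $x$.
\end{proof}

Let $\zeta_f$ denote the zeta function of $V/f$.

\begin{prop}\label{pmeagre}
For every increasing function $M:[0,\infty)\to\RR$, the set
\[
\mathcal K_M:=\{f\in C^\infty(X;(0,\infty)):\ \log|\zeta_f(\lambda)|\leq M(|\lambda|)\text{ for all }\lambda\in\CC\}
\]
is closed and has empty interior.
\end{prop}

\begin{proof}
If $f_j\to f$, then $\zeta_{f_j}\to\zeta_f$ in some upper half plane, by dominated convergence in \eqref{zeta}. If $f_j\in\mathcal K_M$, Vitali's theorem gives convergence on $\CC$. So $\mathcal K_M$ is closed.

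Suppose that $f$ is an interior point. Replacing $V$ by $V/f$, we may assume that $f=1$. Then there are $k$ and $\epsilon$ such that $1+g\in\mathcal K_M$ whenever $\|g\|_{C^k}\leq\epsilon$.

Let $\gamma$ be a primitive closed orbit with large period $T$. Take a bump function $g\geq0$ of height $ce^{-kK_0T}$, supported in a ball of radius $\frac12e^{-K_0T}$ centred on $\gamma$. We can arrange that
\[
\|g\|_{C^k}\leq\epsilon,\qquad\int_\gamma g\geq ce^{-(k+1)K_0T},
\]
with $c$ independent of $\gamma$. By Lemma \ref{lsep}, $g$ vanishes on all closed orbits of period less than $T$.

Put $E=\zeta_{1+g}-\zeta_1$. For $\Im\lambda\geq B$, both $\log\zeta_{1+g}$ and $\log\zeta_1$ are bounded independently of $\gamma$. Their difference is
\begin{equation}\label{difference}
\sum_{T_{\gamma'}\geq T}w_{\gamma'}e^{i\lambda T_{\gamma'}}\big(1-e^{i\lambda\int_{\gamma'}g}\big).
\end{equation}
Hence
\[
|E(\lambda)|\leq Ce^{-(\Im\lambda-B)T},\qquad\Im\lambda\geq B.
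\]
At $\lambda=iB$ all terms in \eqref{difference} are nonnegative. Keeping only $\gamma'=\gamma$, we get $E(iB)\geq e^{-KT}$, with $K$ independent of $\gamma$.

We now use the subharmonicity of $\log|E|$ on the circle with centre $iB$ and radius $R$. On the upper half of the circle we use the bound just proved. On the lower half we use $|E|\leq2e^{M(B+R)}$. This gives
\[
-KT\leq\frac1{2\pi}\int_0^{2\pi}\log|E(iB+Re^{i\phi})|\,d\phi\leq-\frac{RT}\pi+C_R,
\]
with $C_R$ independent of $\gamma$. Fixing $R>\pi K$ and letting $T\to\infty$, we reach a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Put $M_j(R)=je^{jR}$. If \eqref{global} holds for $V/f$ on some half line, then $f\in\bigcup_j\mathcal K_{M_j}$ by Proposition \ref{pgrowth}. This union is meagre by Proposition \ref{pmeagre}.
\end{proof}

\section{Proof of the lower bounds on the number of resonances}

\subsection{Proof of Theorem \ref{thm4}}
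Fix a primitive closed orbit $\gamma$ with $\theta_\gamma<A$, and a number $\tau>\sigma/(A-\theta_\gamma)$. For large $r$, choose a multiple $d$ of $T_\gamma$ in $[\tau\log r,\tau\log r+T_\gamma]$. Put $\psi(t)=\chi(r(t-d))$, where $\chi\in\CIc((-1,1))$, $\chi\geq0$ and $\chi(0)=1$. All terms of $\langle\nu,\psi\rangle$ are nonnegative, so \eqref{iterate} gives
\[
\langle\nu,\psi\rangle\geq cr^{-\tau\theta_\gamma}.
\]
For $A'>A+1$ and every $M$,
\[
|\widehat\psi(\lambda)|\leq C_{M,A'}\,r^{-1+\tau\Im\lambda}\langle\lambda/r\rangle^{-M},\qquad-A'\leq\Im\lambda\leq0.
\]
We apply \eqref{local} with $A'$ in place of $A$. By \eqref{error},
\[
|\langle F_{A'},\psi\rangle|=\frac1{2\pi}\Big|\int_{\Im\lambda=1-A'}\widehat F_{A'}(-\lambda)\widehat\psi(\lambda)\,d\lambda\Big|\leq Cr^{\kappa+1-\tau(A'-1)}.
\]
Let $\eta>0$. The resonances with $|\mu|>r^{1+\eta}$ contribute $\Oo(r^{-\infty})$. We split the others according to whether $\Im\mu>-A$ or not, and obtain
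\[
cr^{-\tau\theta_\gamma}\leq Cr^{-1}N_A(r^{1+\eta})+Cr^{-1-\tau A+(1+\eta)(1+\sigma+\eta)}+Cr^{\kappa+1-\tau(A'-1)}.
\]
Since $\sigma-\tau A<-\tau\theta_\gamma$, the last two terms are $o(r^{-\tau\theta_\gamma})$ if $\eta$ is small and $A'$ is large. Therefore $N_A(r^{1+\eta})\geq cr^{1-\tau\theta_\gamma}$ for all large $r$. Letting $\eta\to0$ and $\tau\to\sigma/(A-\theta_\gamma)$, and then taking the infimum over $\gamma$, we obtain \eqref{lower}.

For the last assertion there are two cases. If $\sigma=0$, then \eqref{lower} shows that every $A>\theta_0$ has the required property. If $\sigma>0$, then by the definition of $\sigma$ there is an $A$ for which $N_A(r)$ is not even $\Oo(r)$.\qed

\subsection{Proof of Theorem \ref{thm5}}
Write $T_0=T_{\gamma_0}$, $\theta=\theta_{\gamma_0}$ and $I_\gamma=\int_\gamma f$. The periods of $V/(1+sf)$ are $T_\gamma(s)=T_\gamma+sI_\gamma$, and the primitive periods $T_\gamma^\#(s)$ are given by the same formula. We have $I_\gamma=0$ for the iterates of $\gamma_0$. By (iii) in \S\ref{anosov}, every other closed orbit leaves a fixed neighbourhood of $\gamma_0$, and so satisfies $I_\gamma\geq c>0$.

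Fix $A>\theta$ and $S>0$. It suffices to prove that $N_A(r)=\Omega(r)$ for almost every $s\in(0,S)$, since we can then use countably many $A$ and $S$. Let $Y=(0,S)+i(0,1)$. For $s\in\overline Y$ and integers $k,l\geq1$ put $\lambda_l=2\pi l/T_0+iB$ and
\[
g_{k,l}(s):=\frac1{k!}\sum_\gamma\frac{T_\gamma^\#(s)\,T_\gamma(s)^k}{|\det(I-\Pg)|}\,e^{i\lambda_lT_\gamma(s)}.
\]
On $\overline Y$ we have $|T_\gamma(s)|\leq C_1T_\gamma$, $|T_\gamma^\#(s)|\leq C_1T_\gamma^\#$, and
\begin{equation}\label{damping}
\Im\big(\lambda_lT_\gamma(s)\big)\geq BT_\gamma+\frac{2\pi l}{T_0}\,I_\gamma\Im s.
\end{equation}
Since $T_\gamma^k/k!\leq e^{T_\gamma}$, the choice of $B$ shows that $g_{k,l}$ is holomorphic in $Y$, continuous on $\overline Y$, and bounded by $CC_1^k$. For $J\geq2$ define
\[
v_J(s):=\frac1{Jk}\sum_{l=J}^{2J-1}\log|g_{k,l}(s)|,\qquad k=\lceil(\log J)^2\rceil.
\]
These functions are subharmonic in $Y$, upper semicontinuous on $\overline Y$, and bounded above by a constant $C_2>0$. We will bound them from below in $Y$, and from above at those real $s$ for which there are few resonances.

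The iterates of $\gamma_0$ contribute positive terms to $g_{k,l}(s)$, and these terms do not depend on $s$ or $l$. Keep the $j$-th iterate, where $0\leq jT_0-k/(B+\theta)\leq T_0$. By \eqref{iterate} and Stirling's formula, the total contribution of the iterates is at least
\[
c\,\frac{(jT_0)^k}{k!}\,e^{-(B+\theta)jT_0}\geq ck^{-1/2}(B+\theta)^{-k}.
\]
By \eqref{damping}, the other orbits contribute $\Oo(C_1^ke^{-cl\Im s})$. This is negligible when $\Im s>0$ is fixed and $l\geq J\to\infty$. Hence
\begin{equation}\label{inside}
\liminf_{J\to\infty}v_J(s)\geq-\log(B+\theta),\qquad s\in Y.
\end{equation}

Next fix $R$ with $B+\theta<R<B+A$, and let $s\in(0,S)$ be such that the flow of $V/(1+sf)$ has $N_A(r)=o(r)$. Then $i^kg_{k,l}(s)$ is the $k$-th Taylor coefficient at $\lambda_l$ of the function $Z$ for this flow. The discs $|\lambda-\lambda_l|<B+A$ lie in $\Im\lambda>-A$ and have bounded overlap. So for all but $o(J)$ of the indices $J\leq l<2J$, the disc contains no resonance. For these indices, \eqref{Zbound} and Cauchy's inequality give $|g_{k,l}(s)|\leq C_sJ^nR^{-k}$. For the others we use the bound $CC_1^k$. Since $\log J=o(k)$, we conclude that $s$ belongs to the Borel set
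\[
\mathcal E:=\{s\in(0,S):\ \limsup_{J\to\infty}v_J(s)\leq-\log R\}.
\]

It remains to show that $\mathcal E$ has measure zero. Let $\omega_z$ be the harmonic measure on $\partial Y$ seen from $z\in Y$. Then $v_J(z)\leq\int v_J\,d\omega_z$, so \eqref{inside} and Fatou's lemma give
\[
-\log(B+\theta)\leq-\omega_z(\mathcal E)\log R+C_2\big(1-\omega_z(\mathcal E)\big).
\]
If $\mathcal E$ had positive measure, then $\omega_z(\mathcal E)$ would tend to $1$ as $z$ approached a density point of $\mathcal E$ vertically. This would imply $R\leq B+\theta$, contrary to the choice of $R$.\qed

\end{document}
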